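\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Alph{thmI}}
\newtheorem{corI}[thmI]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Oi}{\mathcal O_\infty}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ped}{\mathrm{Ped}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Cs}{$\mathrm C^*$}

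\title{Classification of nuclear $\Z$-stable $\mathrm C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify separable, nuclear, $\Z$-stable \Cs-algebras up to stable isomorphism, and the unital ones up to isomorphism. Neither simplicity nor the UCT is assumed. The invariant consists of ideal-related $KK$-theory, the cone of lower semicontinuous traces, and a pairing between them. As a consequence, two such algebras are stably isomorphic as soon as some $^*$-homomorphism between them is invertible on traces and in ideal-related $KK$-theory.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Elliott's programme seeks to classify separable nuclear \Cs-algebras by $K$-theory and traces. This requires a regularity hypothesis, namely absorption of the Jiang--Su algebra $\Z$. Two large classes of $\Z$-stable algebras have been classified from abstract assumptions. The first consists of the simple algebras satisfying the universal coefficient theorem (UCT). A decisive step there was the quasidiagonality theorem of Tikuisis, White and Winter; see \cite[Corollary D]{TWW}, and \cite{CGSTW,STW} for the history. The second consists of the algebras absorbing $\Oi$. Kirchberg classified these by ideal-related $KK$-theory, with no UCT and no condition on the ideal lattice \cite{Ki,Ga2}.

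The first theorem allows traces but no ideals, and the second allows ideals but no traces. When both are present, classification has mostly relied on a given inductive limit structure, as in \cite{DG,GJL,Ro0}. Without the UCT, Schafhauser showed that two unital, simple, separable, nuclear, $\Z$-stable algebras are isomorphic if some unital embedding between them is invertible on $KK$-theory and on traces \cite{Sch}. He also asked for a pairing of $KK$-theory with traces that would give a classification when no embedding is provided. A compatibility condition in $KK$-theory appears in Gardella's recent classification of group actions on simple algebras \cite{Gar}. In this paper we construct a pairing for arbitrary separable nuclear \Cs-algebras, and use it to classify all the $\Z$-stable ones.

Let $A$ be separable, nuclear and stable. Write $T(A)$ for the cone of lower semicontinuous traces $A_+\to[0,\infty]$. This cone determines the ideal lattice of $A$, and so the space $X=\Prim(A)$. Let $\W$ be the Razak--Jacelon algebra, and put
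\[
\C_A:=M(A\otimes\W)/(A\otimes\W),\qquad \rho_A:A\to\C_A,\quad a\mapsto a\otimes1 .
\]
To each ideal $I$ of $A$ we assign the ideal of $\C_A$ generated by $\rho_A(I)$. The \emph{pairing} of $A$ is the class $[\rho_A]\in KK(X;A,\C_A)$.

The coefficient algebra $\C_A$ depends only on $T(A)$. More precisely, we shall see that every isomorphism of topological cones $\gamma:T(B)\to T(A)$ is induced by an isomorphism $\Gamma:A\otimes\W\to B\otimes\W$. The resulting isomorphism $\bar\Gamma:\C_A\to\C_B$ respects the distinguished ideals, and the class $\gamma_*[\rho_A]:=[\bar\Gamma\circ\rho_A]$ does not depend on the choice of $\Gamma$. For an algebra which is not stable, all these objects are by definition those of its stabilisation.

\begin{thmI}\label{thmA}
Let $A$ and $B$ be separable, nuclear, $\Z$-stable \Cs-algebras. Then $A\otimes\K\cong B\otimes\K$ if and only if there exist
\begin{enumerate}[(i)]
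\item an isomorphism of topological cones $\gamma:T(B)\to T(A)$, which we use to identify $\Prim(B)$ with $X=\Prim(A)$, and
\item an invertible element $x\in KK(X;A,B)$,
\end{enumerate}
such that
\[
(\rho_B)_*(x)=\gamma_*[\rho_A]\quad\text{in }KK(X;A,\C_B).
\]
The isomorphism can be chosen to induce $\gamma$ on traces and $x$ on $K$-theory. If $A$ and $B$ are unital, then $A\cong B$ if and only if such a pair exists with $x_*[1_A]=[1_B]$.
\end{thmI}

For simple unital algebras in the UCT class, $[\rho_A]$ is the familiar pairing of $K_0$ with traces (Remark \ref{simple}). So Theorem \ref{thmA} removes both simplicity and the UCT from \cite[Corollary D]{TWW}. As in Kirchberg's theorem, the price is that $K$-theory is replaced by ideal-related $KK$-theory.

\bigskip

We mention three consequences. Let $\Z_0$ be the simple, stably projectionless, monotracial classifiable algebra which is $KK$-equivalent to $\mathbb C$ \cite{Ro0,GL}. Its trace vanishes on $K_0$, and tensoring with it makes the pairing zero. The two remaining parts of the invariant are then linked only through the ideal lattice.

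\begin{corI}\label{corB}
Let $A$ and $B$ be separable and nuclear. Then $A\otimes\Z_0\otimes\K\cong B\otimes\Z_0\otimes\K$ if and only if there is an isomorphism $T(B)\cong T(A)$ such that $A$ and $B$ are $KK(X)$-equivalent for the resulting identification of their primitive ideal spaces.
\end{corI}

For simple algebras in the UCT class this is due to Gong and Lin \cite{GL}; see also the homotopy rigidity theorem of \cite{CDS}. Next, the compatibility condition is automatic for data coming from a $^*$-homomorphism. This extends Schafhauser's rigidity theorem to arbitrary ideal structure.

\begin{corI}\label{corC}
Let $f:A\to B$ be a $^*$-homomorphism between separable, nuclear, $\Z$-stable \Cs-algebras. If $f$ induces a bijection $T(B)\to T(A)$ and is invertible in ideal-related $KK$-theory, then $A\otimes\K\cong B\otimes\K$. If moreover $A$, $B$ and $f$ are unital, then $A\cong B$.
\end{corI}

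Under the UCT, these hypotheses can be checked in ordinary $K$-theory.

\begin{corI}\label{corD}
Let $f:A\to B$ be a $^*$-homomorphism between separable, nuclear, $\Z$-stable \Cs-algebras all of whose ideals satisfy the UCT. Suppose that $f$ induces a bijection $T(B)\to T(A)$, and an isomorphism $K_*(f^{-1}(J))\to K_*(J)$ for every ideal $J$ of $B$. Then $A\otimes\K\cong B\otimes\K$.
\end{corI}

\bigskip

We now describe the proof of Theorem \ref{thmA}. In the simple case, the tracial and $K$-theoretic parts of the problem are separated by the trace-kernel extension \cite{Sch0,CGSTW}. In general no single ideal can do this, since each subquotient carries its own traces, on its own scale. We use instead one fixed unital extension
\[
0\to\W\to\E\to\Oi\to0 .
\]
The ideal $A\otimes\W$ of $A\otimes\E$ remembers only the traces of $A$, and the quotient $A\otimes\Oi$ remembers only its ideal-related $KK$-class. The pairing is the class of the Busby map. So the hypotheses of Theorem \ref{thmA}, together with Kirchberg's uniqueness theorem, give $A\otimes\E\cong B\otimes\E$.

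On the other hand, $\E$ has a faithful trace and satisfies the UCT. It is therefore quasidiagonal by \cite{TWW}, and it even embeds unitally in $\Z$. This produces a $^*$-homomorphism
\[
A\to A\otimes\E\cong B\otimes\E\to B\otimes\Z\cong B,
\]
and likewise one in the other direction. The UCT has been used only for $\E$. To see that the two maps are mutually inverse up to approximate unitary equivalence, we need a uniqueness theorem which is insensitive to ideals. It is proved in Section \ref{S3}, using a comparison theorem from Section \ref{S2}.

The same uniqueness theorem shows that maps out of a $\W$-stable algebra are determined by traces. For existence we return to the strategy of \cite{TWW}: we build two oppositely oriented cones over $A$ with Lebesgue trace, and glue them. Here uniqueness makes the cones equivalent over the whole open interval, so a single gluing suffices. This is done in Section \ref{S4}. It shows that $T(A)$ determines $A\otimes\W\otimes\K$, as conjectured by Robert (see \cite{STW}). We prove that statement in full because Theorem \ref{thmA} depends on it, and make no claim of priority for it. Section \ref{S5} shows that the pairing is well defined, Section \ref{S6} proves Theorem \ref{thmA}, and Section \ref{S7} derives the corollaries.

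\section{Traces, $\W$, and ideal-related $KK$-theory}\label{S1}

\noindent
We collect here the results from the literature on which the paper rests. Ideals are closed and two-sided, $\Q$ is the universal UHF algebra, and $\Ped$ denotes the Pedersen ideal.

A \emph{trace} on $A$ is an additive, homogeneous, lower semicontinuous map $\tau:A_+\to[0,\infty]$ with $\tau(0)=0$ and $\tau(x^*x)=\tau(xx^*)$. By \cite{ERS} the traces form a compact Hausdorff cone $T(A)$, in which $\tau_i\to\tau$ if and only if
\begin{equation}\label{top}
\limsup_i\tau_i((a-\varepsilon)_+)\le\tau(a)\le\liminf_i\tau_i(a),\quad a\in A_+,\ \varepsilon>0 .
\end{equation}
The elements with $\tau+\tau=\tau$ are the traces $\tau_I$ which vanish on an ideal $I$ and are infinite elsewhere. Thus $T(A)$ determines the ideal lattice. The \emph{rank} of $a\in A_+$ is $d_\tau(a)=\lim_n\tau(a^{1/n})$. If $g$ is continuous and nondecreasing with $g(0)=0$, then
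\begin{equation}\label{layer}
\tau(g(a))=\int_0^\infty d_\tau((a-s)_+)\,dg(s).
\end{equation}

\begin{prop}\label{functionals}
\begin{enumerate}[(i)]
\item If $A$ is exact, then $\tau\mapsto d_\tau$ identifies $T(A)$ with the cone of functionals on the Cuntz semigroup $\Cu(A)$.
\item For any $A$ and $x,y\in\Cu(A)$, we have $\lambda(x)\le\lambda(y)$ for all functionals $\lambda$ if and only if, for all $x'\ll x$ and $\varepsilon>0$, there are $m,n\in\mathbb N$ with $m/n>1-\varepsilon$ and $mx'\le ny$.
\end{enumerate}
\end{prop}

Part (i) is \cite[Theorem 4.4]{ERS} combined with the theorem of Haagerup and Kirchberg on quasitraces. Part (ii) is \cite[Proposition 2.2.6]{Ro1}.

Two $^*$-homomorphisms $\phi,\psi:A\to E$ \emph{agree on ranks} if $\lambda[\phi(a)]=\lambda[\psi(a)]$ for all $a\in A_+$ and all functionals $\lambda$ on $\Cu(E)$. If $A$ is exact, each $\lambda$ induces a trace on $A$ through $\phi$ and another through $\psi$, and the condition says that these coincide. If $E$ is exact, it says that $\tau\circ\phi=\tau\circ\psi$ for all $\tau\in T(E)$.

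The algebra $\W$ is simple, separable, nuclear, stably projectionless and $KK$-equivalent to $0$. It has stable rank one and a tracial state $\tau_\W$, of which every densely finite trace is a multiple.

\begin{prop}\label{Wfacts}
Let $D$ be one of $\Z,\Q,\W,\Z_0$, with tracial state $\tau_D$.
\begin{enumerate}[(i)]
\item $\W\otimes D\cong\W$, and every trace-preserving endomorphism of $\W$ is approximately inner \cite{Ja,EGLN}.
\item $M(\W)/\W$ is simple and purely infinite, since $\W$ has continuous scale \cite{Li}.
\item For exact $A$, the map $\tau\mapsto\tau\otimes\tau_D:=\tau\circ(\id\otimes\tau_D)$ is an isomorphism $T(A)\to T(A\otimes D)$.
\item If $B$ is exact and $\W$-stable, taking rank functions is an order isomorphism of $\Cu(B)$ onto a semigroup $L(T(B))$ of functions on $T(B)$, which is defined in terms of the topological cone $T(B)$ alone.
\end{enumerate}
\end{prop}

For (iv), and for (iii) with $D=\W$, see \cite[Theorems 3.2.1 and 5.1.2]{Ro1}. The other cases of (iii) then follow from (i). We also use that $\Z$ has strict comparison \cite{Ror2}, and that for every $k$ there are c.p.c.\ order zero maps $\zeta:M_k\to\Z$ with $\tau_\Z(\zeta(1))$ arbitrarily close to $1$.

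\medskip

Write $B_\infty=\ell^\infty(B)/c_0(B)$, and let $A$ be separable. For $^*$-homomorphisms $\phi,\psi:A\to B_\infty$, write $\phi\sim\psi$ if there is a contraction $v\in B_\infty$ with $v^*\psi(a)v=\phi(a)$ and $v\phi(a)v^*=\psi(a)$ for all $a\in A$. By reindexing, it is enough to solve these equations approximately. They imply
\[
\psi(a)v=v\phi(a),\qquad v^*v\phi(a)=\phi(a),\qquad vv^*\psi(a)=\psi(a).
\]
Hence the unitary
\begin{equation}\label{dilation}
\begin{pmatrix}v&(1-vv^*)^{1/2}\\-(1-v^*v)^{1/2}&v^*\end{pmatrix}
\end{equation}
conjugates $\phi\oplus0$ to $\psi\oplus0$. For maps into a stable algebra $B\subset B_\infty$, the relation $\sim$ is approximate unitary equivalence \cite[Section 3]{Ga1}.

For $\theta:A\to B_\infty$, let $F(\theta)$ be the quotient of $B_\infty\cap\theta(A)'$ by the annihilator of $\theta(A)$. This is a unital \Cs-algebra. If $C$ is separable and unital, and $\Phi:A\otimes C\to B_\infty$ restricts to $\theta$ on $A\otimes1$, then $\Phi$ induces a unital $^*$-homomorphism $\sigma:C\to F(\theta)$ with $\sigma(c)\theta(a)=\Phi(a\otimes c)$.

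If $B$ is separable and $\Z$-stable, there are isomorphisms $m_n:B\otimes\Z\to B$ with $m_n(b\otimes1)\to b$, all unitarily equivalent to one another \cite[Theorem 2.2]{TW}. Applying a subsequence of them coordinatewise gives the following.

\begin{lemma}\label{absorb}
If $B$ is separable and $\Z$-stable and $S\subset B_\infty$ is separable, there is an isomorphism $(B\otimes\Z)_\infty\to B_\infty$ which sends $s\otimes1$ to $s$ for all $s\in S$.
\end{lemma}

For ideal-related $KK$-theory we follow \cite{Ga2}. An \emph{$X$-algebra} is a \Cs-algebra $B$ with an order preserving assignment $U\mapsto B(U)$ of ideals to the open subsets of $X$. It is \emph{tight} if this assignment is a lattice isomorphism. The group $KK(X;A,B)$ is defined for separable $A$ and $\sigma$-unital $B$. If $A$ is tight, a $^*$-homomorphism $\phi:A\to B$ is \emph{$X$-full} if $\phi(A(U))$ generates the ideal $B(U)$ for every $U$.

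\begin{thm}[{Kirchberg; see \cite[Theorems F and G]{Ga2}}]\label{KG}
Let $A$ be a separable, nuclear, stable, $\Oi$-stable, tight $X$-algebra.
\begin{enumerate}[(i)]
\item If $B$ is another such algebra, every invertible element of $KK(X;A,B)$ is induced by an $X$-equivariant isomorphism.
\item If $B$ is any $\sigma$-unital $X$-algebra and $\phi,\psi:A\to B$ are $X$-full with the same class in $KK(X;A,B)$, there is a norm continuous path of contractions $(v_t)_{t\ge0}$ in $B$ with $v_t^*\psi(a)v_t\to\phi(a)$ and $v_t\phi(a)v_t^*\to\psi(a)$ for all $a\in A$.
\end{enumerate}
\end{thm}

Finally we introduce the extension $\E$. By Proposition \ref{Wfacts} (ii), there is a unital copy of $\Oi$ in $M(\W)/\W$. Let $\E\subset M(\W)$ be its preimage, and let $\tau_\E$ be the tracial state on $\E$ extending $\tau_\W$.

\begin{lemma}\label{embedE}
The algebra $\E$ is separable and nuclear, the unital map $\mathbb C\to\E$ is a $KK$-equivalence, and there is a unital embedding $j:\E\to\Z$ with $\tau_\Z\circ j=\tau_\E$.
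\end{lemma}

\begin{proof}
The first two statements hold because $\W$ is $KK$-contractible and $\mathbb C\to\Oi$ is a $KK$-equivalence. In particular $\E$ satisfies the UCT, $K_0(\E)=\mathbb Z[1]$ and $K_1(\E)=0$. The trace $\tau_\E$ is faithful, as $\W$ is an essential ideal.

Now apply the existence theorem of \cite[Section 9]{CGSTW}. For a unital, separable, nuclear domain satisfying the UCT, and a unital, simple, separable, nuclear, finite, $\Z$-stable codomain, it realises by a unital embedding any compatible pair of maps on $K$-theory and tracial states which preserves the unit and takes tracial states to faithful ones.
\end{proof}

\section{A tracial comparison theorem}\label{S2}

\noindent
The aim of this section is Proposition \ref{compare}. It says that two maps which agree on ranks can be intertwined away from an arbitrarily small part of a tensor factor $\Z$. We start with maps into a factor, where the argument is close to that of \cite{CGNN}.

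Given $^*$-homomorphisms $\phi,\psi:A\to E$, a finite set $\F\subset A$ and a contraction $v\in E$, put $\delta_a(v):=\psi(a)v-v\phi(a)$ and
\[
\Delta(v):=\sum_{a\in\F}\Big(\phi(a)^*(1-v^*v)\phi(a)+\delta_a(v)^*\delta_a(v)+\delta_a(v)\delta_a(v)^*\Big)\ge0 .
\]

\begin{lemma}\label{factor}
Let $N$ be a factor with separable predual. Let $\Tr$ be its faithful normal semifinite trace if $N$ is semifinite, and the trace which is infinite on $N_+\setminus\{0\}$ otherwise. Let $A$ be separable and nuclear, and let $\phi,\psi:A\to N$ satisfy $\Tr\circ\phi=\Tr\circ\psi$. Then $\inf_v\omega(\Delta(v))=0$ for every normal state $\omega$.
\end{lemma}

\begin{proof}
Let $K\subset N$ be the norm closed ideal generated by the projections of finite trace. By hypothesis, $I:=\phi^{-1}(K)=\psi^{-1}(K)$. Let $M_\phi$ and $M_\psi$ be the weak closures of $\phi(I)$ and $\psi(I)$, with units $P$ and $P'$. Both are the GNS algebra of the same densely finite trace on $I$. So there is a trace-preserving isomorphism $\Theta:M_\phi\to M_\psi$, and $\Theta(\phi(a)P)=\psi(a)P'$ for all $a\in A$.

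Let $r\in M_\phi$ be a projection of finite trace. Choose another such projection $r'$ so that $r'M_\phi r'$ contains $r$ and $\phi(a)r$ for $a\in\F\cup\F^*$. By Connes' theorem \cite{Co}, these elements lie arbitrarily close in $L^2(\Tr)$ to a finite dimensional unital subalgebra of $r'M_\phi r'$. On that subalgebra, $\Theta$ is implemented by a partial isometry $v_1\in N$ with $v_1^*v_1=r'$. Then $\delta_a(v_1)r$ and $\delta_a(v_1)^*\Theta(r)$ are arbitrarily small in $L^2(\Tr)$. Letting $r$ increase to $P$, we obtain a net of partial isometries $v_1\in K\cap P'NP$ with
\begin{equation}\label{finitepart}
v_1^*v_1\to P\quad\text{and}\quad\delta_a(v_1)\to0\quad(a\in\F)
\end{equation}
in the strong$^*$ topology. If $I=A$, this proves the lemma.

Otherwise $N$ is infinite, and $N/K$ is simple and purely infinite. Fix $v_1$ far out in the net. Take isometries $s_k\in N$ with $\sum_ks_ks_k^*=1$. Put $\phi':=\phi(\cdot)(1-P)$ and $\phi'':=\sum_ks_k\phi'(\cdot)s_k^*$. These maps vanish on $I$, while $\psi$ embeds $A/I$ in $N/K$. By a lemma of Kirchberg \cite[Section 6.3]{Ror1}, a nuclear c.p.c.\ map from a subalgebra of a simple purely infinite algebra into that algebra is a point-norm limit of maps $a\mapsto w^*aw$ with $\|w\|\le1$. Thus for $\varepsilon>0$ there is a contraction $w\in N$ with
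\[
\mathrm{dist}\big(w^*\psi(b)w-\phi''(b),K\big)<\varepsilon,\qquad b\in\{a,a^*a\mid a\in\F\}.
\]
As $v_1\in K$, we may assume $v_1^*w=0$.

Set $w_k:=ws_k(1-P)$. For $y\in K$ we have $s_k^*ys_k\to0$ weakly. So $w_k^*\psi(b)w_k-\phi'(b)$ is the sum of a term of norm at most $\varepsilon$ and a term tending weakly to $0$. Now
\begin{multline*}
\phi'(a)^*(1-w_k^*w_k)\phi'(a)+\delta_a(w_k)^*\delta_a(w_k)\\
=\big(w_k^*\psi(a^*a)w_k-\phi'(a^*a)\big)-2\,\mathrm{Re}\Big(\phi'(a)^*\big(w_k^*\psi(a)w_k-\phi'(a)\big)\Big).
\end{multline*}
Also $w_k^*\to0$ strongly, whence $\delta_a(w_k)^*\to0$ strongly. Finally, $v:=v_1+w_k$ is a contraction with $v^*v=v_1^*v_1+w_k^*w_k$. Together with \eqref{finitepart}, these facts make $\omega(\Delta(v))$ as small as we like.
\end{proof}

\begin{lemma}\label{convex}
Let $A$ be separable and nuclear, let $E$ be a \Cs-algebra, and let $\phi,\psi:A\to E$ agree on ranks. Then $0$ lies in the norm closed convex hull of $\{\Delta(v)\mid v\in E,\ \|v\|\le1\}$.
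\end{lemma}

\begin{proof}
By Proposition \ref{functionals} (ii), agreement on ranks is witnessed by countably many Cuntz subequivalences. So we may assume that $E$ is separable. By the Hahn--Banach theorem, it suffices to show that $\inf_v\omega(\Delta(v))=0$ for each state $\omega$ on $E$. For factor states this follows from \eqref{layer}, Lemma \ref{factor} and Kaplansky's theorem.

In general, let $\omega=\int_Y\omega_y\,d\mu(y)$ be the central decomposition, and let $(v_k)$ be dense in the unit ball of $E$. Given $\varepsilon>0$, partition $Y$ into measurable sets $Y_k$ on which $\omega_y(\Delta(v_k))<\varepsilon$ almost everywhere. The contraction $v=\sum_k\chi_{Y_k}\pi_\omega(v_k)\in\pi_\omega(E)''$ has $\omega(\Delta(v))<\varepsilon$. Kaplansky's theorem replaces it by a contraction in $E$.
\end{proof}

We now turn a convex combination into a single element, using circular coefficients and their matrix models. This device is due to Haagerup and Thorbj\o rnsen \cite{HT1}. Ozawa used it together with $\Z$-stability in \cite{Oz}.

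\begin{prop}\label{compare}
Let $A$ be separable and nuclear, let $B$ be exact, and let $\phi,\psi:A\to B_\infty$ agree on ranks. For every positive contraction $h\in\Z$ with $d_{\tau_\Z}(h)<1$, there is a contraction $v\in(B\otimes\Z)_\infty$ such that
\[
(\psi(a)\otimes1)v=v(\phi(a)\otimes1),\qquad v^*v(\phi(a)\otimes1)=\phi(a)\otimes h^2,\qquad a\in A .
\]
\end{prop}

\begin{proof}
Fix $n$ with $d_{\tau_\Z}(h)<\frac n{n+1}$, and let $P:=1_n\oplus0\in M_{n+1}$. Given a convex combination $\sum_i\lambda_i\Delta(v_i)$ of small norm, put $x_i:=\lambda_i^{1/2}v_i$. Then $\sum x_i^*x_i\le1$ and $\sum x_ix_i^*\le1$. Moreover, for $a\in\F$, the elements
\[
\Big(1-\sum x_i^*x_i\Big)\phi(a),\qquad\sum\delta_a(x_i)^*\delta_a(x_i),\qquad\sum\delta_a(x_i)\delta_a(x_i)^*
\]
are small. Label the generating isometries of $\Oi$ as $\ell_{ikl}$ and $\ell'_{ikl}$, where $i\in\mathbb N$, $k\le n+1$ and $l\le n$. Set
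\[
V:=\tfrac1{\sqrt{n+1}}\sum_{i,k,l}x_i\otimes\ell_{ikl}\otimes e_{kl},\qquad
V':=\tfrac1{\sqrt{n+1}}\sum_{i,k,l}x_i\otimes(\ell'_{ikl})^*\otimes e_{kl}.
\]
Then $V^*V=\sum x_i^*x_i\otimes1\otimes P$ and $V'V'^*=\frac n{n+1}\sum x_ix_i^*\otimes1\otimes1$. The same formulas, with $\delta_a(x_i)$ in place of $x_i$, show that $V$ and $V'$ approximately intertwine $\phi\otimes1$ with $\psi\otimes1$.

Let $\mathcal S\subset\Oi$ be the unital \Cs-algebra generated by the free circular elements $\ell_{ikl}+(\ell'_{ikl})^*$. Let $\F$ grow and reindex. We obtain exact intertwiners $V=VP$ and $V'=V'P$ in $(B\otimes\Oi\otimes M_{n+1})_\infty$ with
\[
V^*V(\phi(a)\otimes1)=\phi(a)\otimes P,\qquad\|V'\|^2\le\tfrac n{n+1},
\]
such that $R:=V+V'$ lies in $(B\otimes\mathcal S\otimes M_{n+1})_\infty$. In $F(\phi\otimes1)$ we have $R^*R\ge\kappa^2P$, where $\kappa=1-\sqrt{n/(n+1)}$. Hence $Y:=R\max(R^*R,\kappa^2)^{-1/2}$ is a contractive intertwiner with $Y^*Y(\phi(a)\otimes1)=\phi(a)\otimes P$.

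By \cite{HT2}, $\mathcal S$ embeds unitally in a quotient $\prod_mM_{k_m}/\bigoplus_mM_{k_m}$. As $B$ is exact, this gives a $^*$-homomorphism from $B\otimes\mathcal S$ to $\prod_m(B\otimes M_{k_m})/\bigoplus_m(B\otimes M_{k_m})$. Reindexing again, we may take the $m$th coordinate $Y_m$ of $Y$ in $B\otimes M_{k_m}\otimes M_{n+1}$.

Choose c.p.c.\ order zero maps $\zeta_m:M_{k_m}\otimes M_{n+1}\to\Z$ such that $\zeta_m(1\otimes P)$ acts as a unit on a positive element of rank greater than $d_{\tau_\Z}(h)$. Strict comparison gives contractions $r_m\in\Z$ with $\zeta_m(1\otimes P)r_m=r_m$ and $r_m^*r_m\to h^2$. The sequence $(\id\otimes\zeta_m)(Y_m)(1\otimes r_m)$ represents the required $v$.
\end{proof}

\section{A uniqueness theorem}\label{S3}

\noindent
We now remove the small error left by Proposition \ref{compare}. The tool is stable uniqueness, as in \cite{TWW,Sch0}. It is applied only to an auxiliary tensor factor $C$, so the ideals of $A$ play no role.

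Let $C$ be separable, unital and nuclear. Let $\pi:C\to\mathcal B(\ell^2)$ be a faithful unital representation of infinite multiplicity, acting by scalar matrices over any coefficient algebra. A $^*$-homomorphism is \emph{full} if it maps each nonzero element to a full element. We use two results of Dadarlat and Eilers.
\begin{enumerate}
\item[(DE1)] Let $H$ be separable. Suppose that unital $^*$-homomorphisms $\alpha_0,\alpha_1:C\to M(H)$ agree modulo $H$ and define the zero class in $KK(C,H)$. Then $\alpha_0\oplus\pi$ and $\alpha_1\oplus\pi$ are approximately unitarily equivalent via unitaries in $1+H\otimes\K$. See \cite[Section 3]{DE1}; $\pi$ is unitally absorbing by \cite{Kas}.
\item[(DE2)] If $\sigma:C\to D$ is unital and full, there are isometries $V_n\in M(D\otimes\K)$ with $\|V_n\pi(c)-\sigma^{\oplus\infty}(c)V_n\|\to0$ for all $c\in C$ \cite[Theorem 2.22]{DE2}.
\end{enumerate}
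The next observation transports an approximate equivalence from one pair of representations to another.

\begin{lemma}\label{move}
Let $\alpha_0,\alpha_1,\beta_0,\beta_1$ be representations of $C$, and let $\mathcal G=\mathcal G^*\subset C$. Let $T$ be a contraction such that, for $c\in\mathcal G$ and $i=0,1$,
\[
\|T\alpha_i(c)-\beta_i(c)T\|\le\delta,\qquad T(\alpha_0(c)-\alpha_1(c))T^*=\beta_0(c)-\beta_1(c).
\]
If $w=1+y$ is a unitary with $T^*Ty=y=yT^*T$, then $w':=1+TyT^*$ is a unitary, and
\[
\|w'\beta_0(c)-\beta_1(c)w'\|\le\|w\alpha_0(c)-\alpha_1(c)w\|+4\delta,\quad c\in\mathcal G .
\]
\end{lemma}

\begin{proof}
The map $z\mapsto TzT^*$ is multiplicative on $\mathrm C^*(y)$, so $w'$ is unitary. Since $\|y\|\le2$, the element $w'\beta_0(c)-\beta_1(c)w'$ is within $4\delta$ of $T(w\alpha_0(c)-\alpha_1(c)w)T^*$.
\end{proof}

\begin{thm}\label{unique}
Let $A$ be separable and nuclear, and let $B$ be separable, exact and $\Z$-stable. Let $C$ be separable, unital and nuclear, with $\mathbb C\to C$ a $KK$-equivalence. Suppose that $\Phi_0,\Phi_1:A\otimes C\to B_\infty$ agree on ranks and have the same restriction $\theta$ to $A\otimes1$. If the map $C\to F(\theta)$ induced by $\Phi_0$ is full, then $\Phi_0\sim\Phi_1$.
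\end{thm}

\begin{proof}
Let $\sigma_0,\sigma_1:C\to D:=F(\theta)$ be the induced maps, and put $E:=F(\theta\otimes1_\Z)\otimes\Z$. This algebra contains commuting unital images of $D$ and of $Z:=\Z\otimes\Z\cong\Z$. It maps unitally to $F(\theta\otimes1_Z)$. By Lemma \ref{absorb}, it is therefore enough to show that $\sigma_0$ and $\sigma_1$ are approximately unitarily equivalent in $E$, or equivalently in $E_\infty$.

\emph{Step 1: a unitary which works off a small part of $Z$.}
Let $h\in\Z$ be a positive contraction with rank less than $1$ and trace close to $1$. Proposition \ref{compare}, applied to $\Phi_0$ and $\Phi_1$, gives $v\in F(\theta\otimes1_\Z)$ with $v\sigma_0(c)=\sigma_1(c)v$ and $|v|=h$. Take $n$ large and a c.p.c.\ order zero map $\zeta:M_n\to\Z$ with $\tau_\Z(\zeta(1))$ close to $1$. If $S\in M_n$ is the nilpotent shift, then
\[
x:=v\otimes\zeta(S^*S)=\big(1\otimes\zeta^{1/2}(S^*)\big)\big(v\otimes\zeta^{1/2}(S)\big)
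\]
is a product of two nilpotents, and so is a limit of invertibles (compare \cite{Ro2}). Hence $x$ is approximated arbitrarily well by elements $u|x|$ with $u\in E$ unitary. Note that $x$ intertwines $\sigma_0$ with $\sigma_1$, and that $|x|=h\otimes\zeta(S^*S)$ lies in $Z$ and has trace close to $1$.

Passing to a sequence of such choices, we get a unitary $u\in E_\infty$ and a positive contraction $e=(e_n)\in Z_\infty$ with $\tau_Z(e_n)\to0$, such that $(u\sigma_0(c)-\sigma_1(c)u)(1-e)=0$ for all $c$. Put $\sigma_1':=\Ad(u^*)\circ\sigma_1$. Then
\[
\sigma_0(c)-\sigma_1'(c)\in H:=\overline{eE_\infty e},\quad c\in C .
\]

\emph{Step 2: stable uniqueness.}
The algebra $D$ commutes with $e$, so $D$ and $\sigma_1'(C)$ multiply $H$ into itself. Choose a separable subalgebra $H_0\subset H$ which contains the above differences and is invariant under multiplication by $\sigma_0(C)$. The class of the pair $(\sigma_0,\sigma_1')$ in $KK(C,H_0)$ restricts to zero on $\mathbb C1$, as both maps are unital. By the hypothesis on $C$, the class is zero.

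Fix a finite set $\mathcal G=\mathcal G^*\subset C$ and $\varepsilon>0$. Apply (DE1), and then Lemma \ref{move} with $T=1\oplus V_n$, where $V_n$ comes from (DE2) for $\sigma_0$. After truncating, we find $N\in\mathbb N$ and a unitary $w\in1+M_{N+1}(H)$ with
\begin{equation}\label{stableeq}
\big\|w(\sigma_0\oplus\sigma_0^{\oplus N})(c)-(\sigma_1'\oplus\sigma_0^{\oplus N})(c)w\big\|<\varepsilon,\quad c\in\mathcal G .
\end{equation}

\emph{Step 3: removing the extra summands.}
Choose $\delta_n\to0$ with $\tau_Z(e_n)/\delta_n\to0$. Let $e_n'=g_n(e_n)$, where $g_n:[0,1]\to[0,1]$ is continuous, vanishes on $[0,\delta_n/2]$ and equals $1$ on $[\delta_n,1]$. Then $e':=(e_n')$ acts as a unit on $H$. The rank of $e_n'$ tends to $0$, and $e_n'$ is orthogonal to $(\delta_n/2-e_n)_+$, whose rank tends to $1$. By strict comparison there are $s_1,\dots,s_N\in Z_\infty$ with $s_i^*s_k=\delta_{ik}e'$ and $e's_i=0$.

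Consider the row $T:=(e'^{1/2},s_1,\dots,s_N)$, for which $T^*T=e'\otimes1_{N+1}$. Its entries commute with $\sigma_0(C)$. The first acts as a unit on $H$, and $Hs_i=0$. So Lemma \ref{move} applies with $\delta=0$, and turns \eqref{stableeq} into a unitary $w'\in E_\infty$ with $\|w'\sigma_0(c)-\sigma_1'(c)w'\|<\varepsilon$ for $c\in\mathcal G$.
\end{proof}

We shall apply Theorem \ref{unique} with $C=\E$ in Section \ref{S6}. For now we take $C$ to be the unitisation $\W^\sim\subset\E$.

\begin{cor}\label{Wunique}
Let $A$ be separable, nuclear and $\W$-stable, and let $B$ be separable, exact and $\Z$-stable. If $\phi,\psi:A\to B_\infty$ agree on ranks, then $\phi\sim\psi$.
\end{cor}

\begin{proof}
Let $j$ be as in Lemma \ref{embedE}, and let $\chi:\W^\sim\to\mathbb C1_\Z$ be the character. Define maps $A\otimes\W^\sim\to M_2(B\otimes\Z)_\infty$ by
\[
\Phi_0:=(\phi\otimes j)\oplus(\psi\otimes\chi),\qquad\Phi_1:=(\phi\otimes\chi)\oplus(\psi\otimes j).
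\]
Both restrict to $\theta:=(\phi\oplus\psi)\otimes1_\Z$. A trace on $A\otimes\Z$ is determined by its restriction to $A$, so $\phi\otimes\id_\Z$ and $\psi\otimes\id_\Z$ agree on ranks. Hence so do $\Phi_0$ and $\Phi_1$.

Let $p,q\in F(\theta)$ be the two diagonal projections. They commute with the unital copy of $\Z$ in $F(\theta)$. If $c\in\W^\sim$ is nonzero, the ideal generated by $\sigma_0(c)$ contains $pj(c)$, and hence $p$, because $\Z$ is simple. By Proposition \ref{compare} it contains $qh^2$ for some nonzero $h\in\Z_+$, and hence $q$. Thus $\sigma_0$ is full. Theorem \ref{unique} gives $\Phi_0\sim\Phi_1$, and so $\phi\otimes j\sim\psi\otimes j$ on $A\otimes\W$.

Write $A=A_0\otimes\W$. An isomorphism $\W\to\W\otimes\W$ gives a map $\kappa:A\to A\otimes\W$. By Proposition \ref{Wfacts} (i), $(\id_A\otimes j)\circ\kappa$ is approximately unitarily equivalent to $\id_A\otimes1_\Z$. Composing with $\kappa$ therefore gives $\phi\otimes1_\Z\sim\psi\otimes1_\Z$, and Lemma \ref{absorb} finishes the proof.
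\end{proof}

\begin{cor}\label{exponentials}
Let $A$ and $B$ be as in Corollary \ref{Wunique}, and let $\phi:A\to B_\infty$ be a $^*$-homomorphism. Every unitary $z\in F(\phi)$ has the form $e^{ik}e^{ik'}$, with $k,k'\in F(\phi)$ self-adjoint of norm at most $\pi$.
\end{cor}

\begin{proof}
Let $k_0\in\Z$ be self-adjoint and uniformly distributed on $[-\pi,\pi]$, and put $u:=e^{ik_0}$. Together with $\phi\otimes1$, the unitaries $z\otimes u$ and $1\otimes u$ define two $^*$-homomorphisms $C(\mathbb T,A)\to(B\otimes\Z)_\infty$. Both factor through the map $C(\mathbb T,A)\otimes\Z\to(B\otimes\Z)_\infty$ given by $\phi$, $z$ and $\id_\Z$. In both cases, applying $\id\otimes\tau_\Z$ to the image of $c\in C(\mathbb T,A)$ in $C(\mathbb T,A)\otimes\Z$ gives the constant function $\int_{\mathbb T}c$. By Proposition \ref{Wfacts} (iii), the two maps agree on ranks.

Corollary \ref{Wunique} now gives a unitary $w\in F(\phi\otimes1)$ with $z\otimes u=wuw^*$. Thus $z\otimes1=e^{iwk_0w^*}e^{-ik_0}$, and Lemma \ref{absorb} applies.
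\end{proof}

\section{Lebesgue trace cones in the presence of ideals}\label{S4}

\noindent
Throughout this section $A$ and $B$ are separable, nuclear, stable and $\W$-stable, and $\gamma:T(B)\to T(A)$ is an isomorphism of topological cones. By Proposition \ref{Wfacts} (iv), there is an order isomorphism $\alpha:\Cu(A)\to\Cu(B)$ with
\begin{equation}\label{alpha}
d_\tau(\alpha[a])=d_{\gamma\tau}(a),\qquad a\in A_+,\ \tau\in T(B).
\end{equation}
Our goal is to realise $\gamma$ by an isomorphism. We first build approximately order zero maps from $A$ to $B$ out of matrix models.

Call a c.p.c.\ map $\psi$ on $A$ \emph{$(\F,\eta)$-order zero} if
\[
\|\psi(ab)\psi(c)-\psi(a)\psi(bc)\|\le\eta,\qquad a,b,c\in\F .
\]
A c.p.c.\ map which satisfies these identities exactly on all of $A$ has order zero. A \emph{test} is a triple $(c,t,g)$, where $c\in A$ is a positive contraction, $0<t<1$, and $g:[0,1]\to[0,1]$ is continuous, nondecreasing and zero on $[0,t]$.

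\begin{lemma}\label{models}
Fix a finite set $\F\subset A$, numbers $\eta,\delta>0$, and finitely many tests $(c_j,t_j,g_j)$.
\begin{enumerate}[(i)]
\item For every proper ideal $\mathfrak q$ of $A$, there is an $(\F,\eta)$-order zero map $\psi:A\to M_k$ which vanishes on $\mathfrak q$ and has $\|\psi(c_j)\|>\|c_j+\mathfrak q\|-\delta$ for all $j$.
\item Let $\omega\in T(A)$ satisfy $d_\omega((c_j-t_j)_+)<\infty$ for all $j$. Then there are $\nu\ge0$ and an $(\F,\eta)$-order zero map $\psi:A\to M_k$, vanishing on $\ker\omega$, with
\[
|\nu\,\Tr(g_j(\psi(c_j)))-\omega(g_j(c_j))|<\delta\quad\text{for all }j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from quasidiagonality of the cone over $A/\mathfrak q$ \cite{Vo}.

For (ii), pass to the quotient by $\ker\omega$, and let $I$ be the ideal generated by the elements $(c_j-t_j)_+$. We may assume $I\ne0$. The rank $d_\omega$ is finite on $\Ped(I)_+$. Let $e$ run through a quasicentral approximate unit of $I$ in $\Ped(I)$. The maps $a\mapsto eae$ are asymptotically order zero. As $c_j^{1/2}e^2c_j^{1/2}\le c_j$, \eqref{layer} gives $\omega(g_j(ec_je))\le\omega(g_j(c_j))$. Also $g_j(ec_je)\to g_j(c_j)\in I$ strictly in $M(I)$. So lower semicontinuity gives $\omega(g_j(ec_je))\to\omega(g_j(c_j))$.

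Fix $e$ far out. On $H:=\overline{eAe}$ the trace $\omega$ is bounded, with norm $\nu_0>0$. Extend $\nu_0^{-1}\omega$ to a tracial state $\omega'$ on the unitisation of $H$. By \cite[Proposition 2.4]{TWW}, there is a c.p.c.\ order zero map $\Omega$ from this unitisation to an ultrapower of $\Q$, such that $\Omega(a)\Omega(1)^{n-1}$ has trace $\omega'(a)$ for all $a$ and $n$. Hence $g(\Omega(a))$ has trace $\omega'(g(a))$ for positive $a$ and continuous $g$. Lift $\Omega$ to a sequence of c.p.c.\ maps into matrix algebras. A suitable term of this sequence, composed with $a\mapsto eae$, is the required $\psi$.
\end{proof}

The next lemma is where the ideal structure is dealt with. Its first step is in the spirit of \cite{BGSW}.

\begin{lemma}\label{approx}
Given a finite set $\F\subset A$, finitely many tests $(c_j,t_j,g_j)$ and $0<\eta<\min_jt_j$, there is an $(\F,\eta)$-order zero map $\sigma:A\to B$ such that, for all $j$ and all $\tau\in T(B)$,
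\begin{align}
\tau(g_j(\sigma(c_j)))&\le(1+\eta)\,d_{\gamma\tau}((c_j-t_j)_+),\label{upper}\\
(\gamma\tau)(g_j(c_j))&\le d_\tau((\sigma(c_j)-t_j+\eta)_+).\label{lower}
\end{align}
\end{lemma}

\begin{proof}
We identify $B\otimes\Q\otimes\K$ with $B$, compatibly with traces. Put $r_j(\tau):=d_{\gamma\tau}((c_j-t_j)_+)$. Choose $y_j\in B_+$ with rank function $r_j$, and let $I_j$ be the ideal it generates.

A \emph{block} is a map $\psi(\cdot)\otimes b$, where $\psi:A\to M_k$ is $(\F,\eta)$-order zero, $b\in B$ is a positive contraction, and for every $j$ either $\|\psi(c_j)\|\le t_j$ or $b\in\Ped(I_j)$. Tensoring with a projection in $\Q\otimes\K$ gives a block any positive rational weight. Call a finite direct sum of weighted blocks \emph{admissible}. An admissible map $\sigma$ is $(\F,\eta)$-order zero, and each $g_j(\sigma(c_j))$ has rank at most a constant multiple of $r_j$.

\emph{Step 1: a small map which generates the correct ideals.}
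Let $\mathfrak p$ be a primitive ideal of $B$, and write $\gamma\tau_{\mathfrak p}=\tau_{\mathfrak q}$. Then $I_j\subset\mathfrak p$ if and only if $\|c_j+\mathfrak q\|\le t_j$. As $\mathfrak p$ is prime, the intersection of those $I_j$ not contained in $\mathfrak p$ is not contained in $\mathfrak p$. So its Pedersen ideal has a positive element $b$ with $\|b\|=\|b+\mathfrak p\|=1$. Take $\psi$ from Lemma \ref{models} (i), with $\delta=\eta/2$. Then $\psi\otimes b$ is a block. Whenever $\|c_j+\mathfrak q\|>t_j-\eta/2$, the element $(\psi(c_j)\otimes b-t_j+\eta)_+$ is nonzero modulo $\mathfrak p$.

It follows that, as $\mathfrak p$ varies, these elements generate an ideal containing a representative of $\alpha[(c_j-t_j+\eta/2)_+]$. Since $[y_j]$ is compactly contained in this class, a multiple of a finite sum of them dominates $[y_j]$. Add finitely many of the blocks, and give the sum a small weight. This yields an admissible $\sigma_0$ and a number $0<\eta'\le\eta/2$ with
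\begin{equation}\label{small}
\tau(g_j(\sigma_0(c_j)))\le\tfrac\eta2r_j(\tau),\qquad d_\tau((\sigma_0(c_j)-t_j+\eta)_+)\ge\eta'r_j(\tau)
\end{equation}
for all $j$ and $\tau$.

\emph{Step 2: the main part.}
We claim that there is an admissible $\sigma_1$ with
\begin{equation}\label{mainpart}
|\tau(g_j(\sigma_1(c_j)))-(\gamma\tau)(g_j(c_j))|\le\eta'r_j(\tau)\quad\text{whenever }r_j(\tau)<\infty .
\end{equation}
The sets $K_j:=\{\tau\mid r_j(\tau)\le1\}$ are compact and convex. By \eqref{top}, evaluation at a positive element is continuous on any set of traces on which its rank is bounded. So both terms on the left of \eqref{mainpart} are continuous affine functions on $K_j$. The tuples of such functions which come from admissible maps are closed under rational convex combinations. By the Hahn--Banach theorem, it suffices to approximate at finitely many points of each $K_j$. After repeating tests, we may assume that there is one point $\tau_j\in K_j$ for each $j$. By \eqref{layer} and \eqref{alpha}, the quantity $(\gamma\tau)(g_j(c_j))$ depends only on $\tau|_{I_j}$, and is monotone and countably additive in $\tau|_{I_j}$.

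Let $z_j\in B^{**}$ be the central support of $I_j$. The trace $\tau_j|_{I_j}$ is densely finite, so it extends to a normal semifinite trace $\bar\tau_j$ on $B^{**}$ supported under $z_j$. The sum $\bar\tau:=\sum_j\bar\tau_j$ is again semifinite, and $\bar\tau_j=\bar\tau(h_j\,\cdot\,)$ for central positive contractions $h_j$. Fix $\delta>0$. Partition the support of $\bar\tau$ into countably many nonzero central projections $w_l$, such that for all $j$ and $l$,
\[
w_lz_j\in\{0,w_l\},\qquad\lambda_{jl}w_l\le h_jw_l\le(1+\delta)\lambda_{jl}w_l
\]
with scalars $\lambda_{jl}\ge0$. Put $\omega_l:=\gamma\big(\bar\tau(w_l\,\cdot\,)|_B\big)\in T(A)$ and $S_l:=\{j\mid w_l\le z_j\}$.

Choose a positive $e_l\in\Ped(\bigcap_{j\in S_l}I_j)$ with $w_le_l\ne0$, and let $p_l:=w_l\chi_{(0,\infty)}(e_l)$. Then $0<\bar\tau(p_l)<\infty$, and $\mu_{jl}:=\bar\tau_j(p_l)/\bar\tau(p_l)$ lies between $\lambda_{jl}$ and $(1+\delta)\lambda_{jl}$. Therefore, with the convention $0\cdot\infty=0$, the sum
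\[
\sum_l\mu_{jl}\,\omega_l(g_j(c_j))
\]
equals $(\gamma\tau_j)(g_j(c_j))\le1$ up to a factor between $(1+\delta)^{-1}$ and $1+\delta$. So it is enough to approximate, for a single $l$, the tuple $(\mu_{jl}\,\omega_l(g_j(c_j)))_j$ by the values of a weighted block.

If $\mu_{jl}>0$, then $d_{\omega_l}((c_j-t_j)_+)<\infty$. Apply Lemma \ref{models} (ii) to $\omega_l$ and these tests, obtaining $\psi$ and $\nu$. If $j\notin S_l$, then $(c_j-t_j)_+\in\ker\omega_l$, and so $\|\psi(c_j)\|\le t_j$. Hence $\psi\otimes b$ is a block for every positive contraction $b\in\overline{e_lBe_l}$. Let $b\to p_l$ strongly. The traces $\tau_j$ with $j\in S_l$ are bounded on $\overline{e_lBe_l}$, so
\[
\tau_j(g_j(\psi(c_j)\otimes b))\to\Tr(g_j(\psi(c_j)))\,\bar\tau_j(p_l).
\]
This also holds for $j\notin S_l$, when both sides are zero. A rational weight close to $\nu/\bar\tau(p_l)$ gives the required approximation, and \eqref{mainpart} is proved.

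Set $\sigma:=\sigma_0\oplus\sigma_1$. If $r_j(\tau)<\infty$, adding \eqref{small} and \eqref{mainpart} gives \eqref{upper} and \eqref{lower}. If $r_j(\tau)=\infty$, then \eqref{upper} is vacuous and \eqref{lower} follows from \eqref{small}.
\end{proof}

For a functional $\lambda$ on $\Cu(B_\infty)$, let $\tau_\lambda\in T(B)$ be the trace that it induces on $B$. The next lemma is the counterpart of \cite[Lemma 2.6]{TWW}.

\begin{lemma}\label{cone}
There is a $^*$-homomorphism $\acute\Phi:C_0((0,1],A)\to B_\infty$ through which every functional $\lambda$ induces the trace $c\mapsto(\gamma\tau_\lambda)\big(\int_0^1c(t)\,dt\big)$.
\end{lemma}

\begin{proof}
Take $c$ in a countable dense set of positive contractions, rationals $0<t<t'<1$, and the test $(c,t,g)$ with $g$ rising from $0$ at $t$ to $1$ at $t'$. Apply Lemma \ref{approx} to larger and larger finite sets of these data, with $\eta_n\to0$. We get maps $\sigma_n$ which induce a c.p.c.\ order zero map $\sigma:A\to B_\infty$. By Proposition \ref{Wfacts} (iv), for any $m$ and all large $n$,
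\begin{align*}
m[(\sigma_n(c)-t')_+]&\le(m+1)\alpha[(c-t)_+],\\
\alpha[(c-t')_+]&\le[(\sigma_n(c)-t+\eta_n)_+].
\end{align*}
A sequence of subequivalences $a_n\precsim(b_n-\delta)_+$ with $\delta>0$ fixed gives $(a_n)\precsim(b_n)$ in $B_\infty$. So these inequalities pass to $B_\infty$ after an arbitrarily small decrease of $t$ on the right. Let $m\to\infty$, and use lower semicontinuity and density. We find that
\begin{equation}\label{spectral}
\lambda[(\sigma(c)-s)_+]=d_{\gamma\tau_\lambda}((c-s)_+),\qquad c\in A_+,\ s\ge0 .
\end{equation}

Let $\hat\sigma:C_0((0,1],A)\to B_\infty$ be the $^*$-homomorphism with $\hat\sigma(\iota\otimes a)=\sigma(a)$, where $\iota(s)=s$. Fix $\lambda$. Let $\omega$ be the trace it induces through $\hat\sigma$, and put $\tau:=\gamma\tau_\lambda$. Applying \eqref{spectral} and \eqref{layer} to $a^{1/m}$ gives
\begin{equation}\label{moments}
\omega((\iota^m\otimes a-\varepsilon)_+)=\tau((a-\varepsilon)_+),\qquad a\in A_+,\ m\in\mathbb N,\ \varepsilon\ge0 .
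\end{equation}
For positive $c\in C_0((0,1],A)$, put $c'(s):=\int_0^1c(st)\,dt$ and $a:=c'(1)$. We claim that $\omega(c')=\tau(a)$.

As $\|\iota^mc'-\iota^m\otimes a\|\to0$, for $\varepsilon>0$ and large $m$ we have
\[
\omega(c')\ge\omega(\iota^mc')\ge\omega((\iota^m\otimes a-\varepsilon)_+)=\tau((a-\varepsilon)_+).
\]
For the reverse inequality we may assume that $\tau(a)<\infty$ and, by lower semicontinuity, that $c$ vanishes near $0$. Since $c'(s)\le s^{-1}a$, we have $c'\le f\otimes a$ for some $f\in C_0((0,1])_+$ with $f(1)=1$. By \eqref{moments}, the measure $f\mapsto\omega(f\otimes a)$ has all its positive moments equal to $\tau(a)$. It is therefore the point mass of weight $\tau(a)$ at $1$, and $\omega(c')\le\tau(a)$.

Finally, let $k\in\Z$ be uniformly distributed on $[0,1]$. The $^*$-homomorphism $C_0((0,1],A)\to C_0((0,1],A)\otimes\Z$ which replaces $\iota$ by $\iota\otimes k$ sends $c$ to an element with slice $c'$ under $\id\otimes\tau_\Z$. Compose it with $\hat\sigma\otimes\id_\Z$, and return to $B_\infty$ by Lemma \ref{absorb}. By the claim and Proposition \ref{Wfacts} (iii), the resulting map is as required.
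\end{proof}

\begin{thm}\label{Wclass}
Let $A$ and $B$ be separable, nuclear, stable and $\W$-stable. Every isomorphism of topological cones $\gamma:T(B)\to T(A)$ is induced by an isomorphism $A\to B$.
\end{thm}

\begin{proof}
Let $\grave\Phi:C_0([0,1),A)\to B_\infty$ be obtained from $\acute\Phi$ by reflecting the interval. The restrictions of $\grave\Phi$ and $\acute\Phi$ to the $\W$-stable algebra $C_0((0,1),A)$ agree on ranks. By Corollary \ref{Wunique}, there is a contraction $v\in B_\infty$ with $v^*\grave\Phi(c)v=\acute\Phi(c)$ and $v\acute\Phi(c)v^*=\grave\Phi(c)$ for $c\in C_0((0,1),A)$. Consequently
\[
\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}\mapsto
\begin{pmatrix}\grave\Phi(x_{11})&\grave\Phi(x_{12})v\\v^*\grave\Phi(x_{21})&\acute\Phi(x_{22})\end{pmatrix}
\]
is a $^*$-homomorphism on the nuclear algebra of those $x\in C([0,1],M_2(A))$ with $x(0)\in A\otimes e_{11}$ and $x(1)\in A\otimes e_{22}$. Compose it with
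\[
a\mapsto a\otimes\begin{pmatrix}1-t&\sqrt{t(1-t)}\\\sqrt{t(1-t)}&t\end{pmatrix},
\]
and identify $M_2(B)$ with $B$. This gives a $^*$-homomorphism $\Psi:A\to B_\infty$. A trace on the intermediate algebra is the sum of its values on the two diagonal entries. So $\lambda$ induces through $\Psi$ the trace $\frac12\gamma\tau_\lambda+\frac12\gamma\tau_\lambda=\gamma\tau_\lambda$.

Any reparametrisation of $\Psi$, along a sequence of indices tending to infinity, has the same property. It is therefore equivalent to $\Psi$ by Corollary \ref{Wunique}. By \eqref{dilation} and the reparametrisation theorem \cite[Theorem 4.3]{Ga1}, there is a $^*$-homomorphism $\phi:A\to B$ with $\phi\sim\Psi$. Then $[\phi(a)]$ and $\alpha[a]$ agree on all functionals of $\Cu(B_\infty)$. By Proposition \ref{functionals} (ii), they agree on all functionals of $\Cu(B)$. That is, $\phi$ induces $\gamma$.

In the same way, some $\psi:B\to A$ induces $\gamma^{-1}$. By Corollary \ref{Wunique}, $\psi\circ\phi$ and $\phi\circ\psi$ are approximately unitarily equivalent to the identity maps. Elliott's intertwining argument \cite[Corollary 2.3.4]{Ror1} completes the proof.
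\end{proof}

\section{The pairing}\label{S5}

\noindent
Let $A$ and $B$ be separable, nuclear and stable, and let $\gamma:T(B)\to T(A)$ be an isomorphism. By Theorem \ref{Wclass}, there is an isomorphism $\Gamma:A\otimes\W\to B\otimes\W$ with $(\tau\otimes\tau_\W)\circ\Gamma=\gamma\tau\otimes\tau_\W$ for all $\tau$. In this section we verify the two assertions about $\bar\Gamma$ made in the introduction. A bar denotes the extension of a nondegenerate map to multiplier or corona algebras.

\begin{lemma}\label{equivariant}
If $\Gamma(I\otimes\W)=J\otimes\W$, then $\bar\Gamma$ maps the ideal generated by $\rho_A(I)$ onto the ideal generated by $\rho_B(J)$.
\end{lemma}

\begin{proof}
By symmetry, one inclusion suffices. Let $a\in I$ be a positive contraction, let $\varepsilon>0$, and put $a':=(a-\varepsilon)_+$. Pick a nonzero $w\in\W_+$ and a smaller cut-down $w'\neq0$ of it. Then $[\Gamma(a'\otimes w')]\ll[\Gamma(a\otimes w)]$ in $\Cu(J\otimes\W)$. As $J$ is stable, it follows that there are $b\in J_+$ and $\delta>0$ such that $b':=(b-\delta)_+$ satisfies $d_{\gamma\tau}(a')\le d_\tau(b')$ for all $\tau\in T(B)$.

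Choose commuting positive contractions $d_n\in\W$ with $\sum_nd_n=1$ strictly and $d_nd_m=0$ for $|n-m|>1$. By Proposition \ref{Wfacts} (iv), $\Gamma(a'\otimes d_n)\precsim b'\otimes d_n$. So there are $r_n\in B\otimes\W$ with $r_n^*r_n=(\Gamma(a'\otimes d_n)-2^{-n})_+$, and with $r_nr_n^*$ in the hereditary subalgebra generated by $b'\otimes d_n$. The sums $R_0:=\sum_nr_{2n}$ and $R_1:=\sum_nr_{2n+1}$ converge strictly. They satisfy $(g(b)\otimes1)R_i=R_i$, for any continuous $g$ with $g(0)=0$ and $g=1$ on $[\delta,\infty)$. Since $R_0^*R_0+R_1^*R_1$ has image $\bar\Gamma(\rho_A(a'))$ in $\C_B$, this element lies in the ideal generated by $\rho_B(b)$.
\end{proof}

Independence of $\Gamma$ comes from a patching argument. It is modelled on the procedure of \cite[Sections 4 and 5]{TWW}, but uses infinitely many intervals.

\begin{lemma}\label{patch}
Let $N$ and $N'$ be separable, nuclear, stable and $\W$-stable. Let $\phi_0,\phi_1:N\to N'$ be nondegenerate $^*$-homomorphisms which agree on traces, and let $S\subset M(N)$ be separable. Then there is a unitary $v\in M(N')/N'$ with $v\bar\phi_0(s)v^*=\bar\phi_1(s)$ in $M(N')/N'$ for all $s\in S$.
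\end{lemma}

\begin{proof}
Let $(s_i)$ be dense in $S$. We write $\approx$ for equality up to errors which are summable in $n$. Choose an approximate unit $(e_n)$ of $N$ with $e_0=0$ and $e_{n+1}e_n=e_n$, and put
\[
d_n:=e_{2n+2}-e_{2n},\qquad f_n:=1-e_{2n+1},\qquad o_n:=(d_{n-1}d_n)^{1/2}.
\]
Then $\sum_nd_n=1$ strictly, $f_no_n=0$ and $f_{n-1}o_n=o_n$. By quasicentrality we can arrange that $[s_i,d_n^{1/2}]\approx0$ and $[s_i,f_n^{1/2}]\approx0$, uniformly for $i\le n$. Let $\F_n$ consist of $d_m^{1/2}$ and $o_m$ for $m\le n+1$, together with $s_id_n^{1/2}$ for $i\le n$.

By Corollary \ref{Wunique}, there are unitaries $u_n\in M(N')$ with $\Ad(u_n)\circ\phi_0\to\phi_1$ pointwise, as fast as we please. The unitaries $u_n^*u_{n+1}$ then almost commute with $\phi_0$ on large finite sets. Apply Corollary \ref{exponentials} to a hypothetical sequence of counterexamples. It shows that, if the convergence is fast enough, there are self-adjoint $k_n,k_n'\in N'$ of norm at most $\pi$ such that, uniformly for $x\in\F_n$,
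\[
[k_n,\phi_0(x)]\approx0,\qquad[k_n',\phi_0(x)]\approx0,\qquad u_ne^{ik_n}e^{ik_n'}\phi_0(x)\approx u_{n+1}\phi_0(x).
\]
With $b_n:=\bar\phi_0(f_n^{1/2})$, define unitaries
\[
v_n:=u_n\exp(ib_nk_nb_n)\exp(ib_nk_n'b_n).
\]
Then $v_n\phi_0(x)\approx\phi_1(x)v_n$ for $x\in\F_n$. Moreover
\[
v_n\phi_0(o_n)=u_n\phi_0(o_n)\approx v_{n-1}\phi_0(o_n),
\]
because $f_no_n=0$ and $f_{n-1}o_n=o_n$.

Put $x_n:=\phi_1(d_n^{1/2})v_n\phi_0(d_n^{1/2})\in N'$. The preceding relations give
\[
x_n^*x_m\approx\phi_0(d_nd_m),\qquad x_nx_m^*\approx\phi_1(d_nd_m),\qquad|n-m|\le1,
\]
and all these products vanish for $|n-m|>1$. They also give $\bar\phi_1(s_i)x_n\approx x_n\bar\phi_0(s_i)$ for each $i$. So $\sum_nx_n$ converges strictly, and its image in $M(N')/N'$ is the required unitary.
\end{proof}

Apply Lemma \ref{patch} to two choices of $\Gamma$, with $S=A\otimes1$. The two resulting maps $\bar\Gamma\circ\rho_A$ are unitarily equivalent in $\C_B$. Together with Lemma \ref{equivariant}, this justifies the following definition.

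\begin{defn}\label{defpair}
Identify $\Prim(B)$ with $X=\Prim(A)$ by means of $\gamma$. Then
\[
\gamma_*[\rho_A]:=[\bar\Gamma\circ\rho_A]\in KK(X;A,\C_B),
\]
where $\Gamma:A\otimes\W\to B\otimes\W$ is any isomorphism inducing $\gamma$.
\end{defn}

\section{Proof of Theorem \ref{thmA}}\label{S6}

\noindent
We first show that the $\E$-stabilisation determines the $\Z$-stabilisation. For a separable $\Z$-stable algebra $A$, fix an isomorphism $m_A:A\otimes\Z\to A$ whose inverse is approximately unitarily equivalent to $a\mapsto a\otimes1$. Define
\begin{align*}
i_A&:A\to A\otimes\E,\quad a\mapsto a\otimes1,\\
\pi_A&:=m_A\circ(\id\otimes j):A\otimes\E\to A .
\end{align*}
In this section $\approx_u$ denotes approximate unitary equivalence. Thus $\pi_A\circ i_A\approx_u\id_A$.

\begin{prop}\label{descent}
Let $A$ and $B$ be separable, nuclear, stable and $\Z$-stable. Let $\Lambda:A\otimes\E\to B\otimes\E$ be an isomorphism with $\Lambda(A\otimes\W)=B\otimes\W$. Then $f:=\pi_B\circ\Lambda\circ i_A$ is approximately unitarily equivalent to an isomorphism $A\to B$. It induces the same map $T(B)\to T(A)$ as the restriction of $\Lambda$ to $A\otimes\W$.
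\end{prop}

\begin{proof}
Put $\mu:=\pi_B\circ\Lambda$. For $\tau\in T(B)$ we have $\tau\circ\pi_B=\tau\otimes\tau_\E$. Let $(e_n)$ be an approximate unit of $\W$, so that $\tau_\E(e_n)\to1$. For $y\in(B\otimes\E)_+$,
\[
(\id\otimes\tau_\E)(y^{1/2}(1\otimes e_n)y^{1/2})\to(\id\otimes\tau_\E)(y)
\]
in norm. Hence
\begin{equation}\label{minimal}
(\tau\otimes\tau_\E)(y)=\sup\{(\tau\otimes\tau_\W)(y')\mid y'\in B\otimes\W,\ 0\le y'\le y\}.
\end{equation}
The restriction of $\tau\circ\mu$ to $A\otimes\W$ has the form $\tau'\otimes\tau_\W$. Since $\Lambda$ preserves the ideals, \eqref{minimal} and its analogue for $A$ show that $\tau\circ\mu=\tau'\otimes\tau_\E$. In particular $\tau'=\tau\circ f$. This proves the last assertion.

It also shows that the maps
\[
f\otimes j,\quad\mu\otimes1_\Z:\ A\otimes\E\to B\otimes\Z
\]
agree on traces. Both restrict to $f\otimes1$ on $A\otimes1$. The map $\E\to F(f\otimes1)$ induced by $f\otimes j$ is the embedding $j$ followed by a unital map on the simple algebra $\Z$, so it is full. By Theorem \ref{unique}, $\mu\otimes1_\Z\approx_uf\otimes j$. Since $m_B\circ(f\otimes\id_\Z)\approx_uf\circ m_A$, composing with $m_B$ gives
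\[
\pi_B\circ\Lambda\approx_uf\circ\pi_A .
\]
Put $g:=\pi_A\circ\Lambda^{-1}\circ i_B$. Then
\[
f\circ g\approx_u\pi_B\circ\Lambda\circ\Lambda^{-1}\circ i_B\approx_u\id_B .
\]
By symmetry $g\circ f\approx_u\id_A$, and Elliott's intertwining argument applies.
\end{proof}

The second ingredient is a standard property of corona algebras; compare \cite{MT,PW}.

\begin{lemma}\label{corona}
Let $N$ and $C$ be separable, and let $\beta_0,\beta_1:C\to M(N)/N$ be $^*$-homomorphisms. Suppose that $(v_t)$ is a norm continuous path of contractions in $M(N)/N$ with $v_t^*\beta_1(c)v_t\to\beta_0(c)$ and $v_t\beta_0(c)v_t^*\to\beta_1(c)$ for all $c$. Then some unitary in $M_2(M(N))$ conjugates $\beta_0\oplus0$ to $\beta_1\oplus0$.
\end{lemma}

\begin{proof}
Lift $(v_t)$ to a continuous path of contractions in $M(N)$. Sample it to obtain a sequence $(w_n)$ with $\|w_{n+1}-w_n\|\to0$, whose images satisfy the same limit relations. Take an approximate unit with $e_0=0$ and $e_{n+1}e_n=e_n$, and put $d_n:=e_{n+1}-e_n$. Choose it so far out, and so nearly central, that the following hold for fixed lifts $b_0,b_1$ of $\beta_0(c),\beta_1(c)$, with $c$ in a countable dense set. First, $d_n^{1/2}$ asymptotically commutes with $b_0$, $b_1$ and the $w_m$ for $m\le n+1$. Second,
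\[
\|(w_n^*b_1w_n-b_0)d_n^{1/2}\|\to0,\qquad\|(w_nb_0w_n^*-b_1)d_n^{1/2}\|\to0 .
\]
Then $w:=\sum_nd_n^{1/2}w_nd_n^{1/2}$ is a contraction in $M(N)$ with $w^*b_1w\equiv b_0$ and $wb_0w^*\equiv b_1$ modulo $N$. Apply \eqref{dilation} to $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
An isomorphism $\theta:A\otimes\K\to B\otimes\K$ gives a compatible pair $(\gamma,x)$, as one sees by taking $\Gamma=\theta\otimes\id_\W$.

Conversely, let $(\gamma,x)$ be given. Replace $A$ and $B$ by their stabilisations, and choose $\Gamma$ inducing $\gamma$ by Theorem \ref{Wclass}. Let $\beta_A:A\otimes\Oi\to\C_A$ be the Busby map of the essential extension
\[
0\to A\otimes\W\to A\otimes\E\to A\otimes\Oi\to0,
\]
and define $\beta_B$ likewise. The restriction of $\beta_A$ to $A\otimes1$ is $\rho_A$, and $\beta_A$ is $X$-full.

The inclusions $A\to A\otimes\Oi$ and $B\to B\otimes\Oi$ are $KK(X)$-equivalences. By Theorem \ref{KG} (i), there is an isomorphism $\Theta:A\otimes\Oi\to B\otimes\Oi$ whose class corresponds to $x$ under them. Consider
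\[
\bar\Gamma\circ\beta_A,\quad\beta_B\circ\Theta:\ A\otimes\Oi\to\C_B .
\]
Both maps are $X$-full, the first by Lemma \ref{equivariant}. Their restrictions to $A\otimes1$ have classes $\gamma_*[\rho_A]$ and $(\rho_B)_*(x)$, which are equal by hypothesis. So the two maps have the same $KK(X)$-class. By Theorem \ref{KG} (ii) and Lemma \ref{corona}, some unitary $U\in M_2(M(B\otimes\W))$ conjugates $(\bar\Gamma\circ\beta_A)\oplus0$ to $(\beta_B\circ\Theta)\oplus0$.

It follows that $\Ad(U)\circ(\bar\Gamma\otimes\id_{M_2})$ restricts to an isomorphism
\[
(A\otimes\E)\otimes e_{11}+M_2(A\otimes\W)\ \longrightarrow\ (B\otimes\E)\otimes e_{11}+M_2(B\otimes\W).
\]
The stable algebras $A\otimes\E$ and $B\otimes\E$ are full corners of the two sides. Brown's theorem \cite{Br} therefore gives an isomorphism $\Lambda:A\otimes\E\to B\otimes\E$ carrying $A\otimes\W$ onto $B\otimes\W$. The identifications used are implemented by multiplier isometries. So $\Lambda$ induces $\gamma$ on the traces of the ideals, and $\Theta_*$ on the $K$-theory of the quotients.

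By Proposition \ref{descent}, $\pi_B\circ\Lambda\circ i_A$ is approximately unitarily equivalent to an isomorphism $A\to B$ which induces $\gamma$. On $K$-theory, the quotient map $B\otimes\E\to B\otimes\Oi$ is an isomorphism, and $(\pi_B)_*$ is inverse to $(i_B)_*$. So this isomorphism induces $x_*$.

Finally, suppose that the original algebras are unital and that $x_*[1_A]=[1_B]$. The isomorphism $A\otimes\K\to B\otimes\K$ sends $1_A\otimes e_{11}$ to a full projection with the same $K_0$-class as $1_B\otimes e_{11}$. Unital $\Z$-stable algebras have cancellation of full projections \cite{Ji}. So the two projections are equivalent, and $A\cong B$.
\end{proof}

\section{Consequences: $\Z_0$-stability and rigidity}\label{S7}

\begin{proof}[Proof of Corollary \ref{corB}]
The algebra $A\otimes\Z_0$ has the same cone of traces as $A$, and is $KK(X)$-equivalent to $A$. So by Theorem \ref{thmA} it suffices to show that $[\rho_{A\otimes\Z_0}]=0$ for every stable, separable, nuclear $A$.

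Put $N:=\Z_0\otimes\W\cong\W$, and let $\iota:\Z_0\to M(N)$ be the map $z\mapsto z\otimes1$. Projections over $M(N)$ correspond to countably generated Hilbert $N$-modules. As $N$ has stable rank one, these modules are classified by their Cuntz classes \cite{CEI}, and hence by their traces. So the trace is injective on $K_0(M(N))$. It vanishes on the image of $K_0(\Z_0)$, and $\Z_0$ is $KK$-equivalent to $\mathbb C$. Therefore $[\iota]=0$ in $KK(\Z_0,M(N))$.

Now $\rho_{A\otimes\Z_0}$ is the composition of $\id_A\otimes\iota$ with the natural map $A\otimes M(N)\to\C_{A\otimes\Z_0}$. The latter is $X$-equivariant, because $\iota(\Z_0)$ generates the simple algebra $M(N)/N$ as an ideal. Hence $[\rho_{A\otimes\Z_0}]=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Stabilise. The map $\gamma:T(B)\to T(A)$ induced by $f$ is a continuous bijection of compact Hausdorff cones, and so is an isomorphism. In particular $f(A)$ is full in $B$. By Brown's theorem we may replace $B$ with the hereditary subalgebra generated by $f(A)$, which is stable and $\Z$-stable. So assume that $f$ is nondegenerate.

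Let $\Gamma$ be an isomorphism inducing $\gamma$. Lemma \ref{patch}, applied to $\Gamma$ and $f\otimes\id_\W$, shows that $\bar\Gamma\circ\rho_A$ is unitarily equivalent to $\rho_B\circ f$. Thus $(\gamma,[f])$ satisfies the hypotheses of Theorem \ref{thmA}, including the condition on units when $f$ is unital.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
The bijection on traces identifies the two ideal lattices through $J\mapsto f^{-1}(J)$. By the UCT, each restriction $f^{-1}(J)\to J$ is a $KK$-equivalence. Hence $f$ is invertible in ideal-related $E$-theory \cite[Theorem 3.10]{DM}. For separable, nuclear, tight $X$-algebras, this theory agrees with $KK(X)$ by \cite{Ga3}. Now apply Corollary \ref{corC}.
\end{proof}

\begin{remark}\label{simple}
We indicate how the invariant specialises to Elliott's; this is not used above. Let $A$ and $B$ be simple, unital, nuclear and $\Z$-stable, with tracial states. Then $X$ is a point, and the distinguished ideal of $\C_B$ is Morita equivalent to $M(B\otimes\W)/(B\otimes\W)$. This corona has trivial $K_1$, and its $K_0$-group is the space of continuous affine functions on the tracial states of $B$; see \cite{LN}. These groups are divisible. So if $A$ satisfies the UCT, the condition in Theorem \ref{thmA} reads $\tau(x_*p)=(\gamma\tau)(p)$ for $p\in K_0(A)$ and $\tau$ a tracial state on $B$. This is the usual compatibility between $K_0$ and traces.
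\end{remark}

\end{document}
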